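\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\case}[2]{\medskip\noindent{\bf Case #1\ } {\it #2}\smallskip}

\title{On the number of cycles needed in a cycle-factor\\ of a regular digraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A cycle-factor of a digraph is a set of disjoint directed cycles covering all its vertices. We prove that every $d$-regular digraph on $n$ vertices has a cycle-factor with $O(n/d)$ cycles, and that one can be found in randomised polynomial time. This is best possible up to the constant, and removes a factor $\log d$ from the best earlier bound. In particular, the directed form of the Magnant--Martin conjecture holds up to a constant factor, and every $d$-regular graph of even degree, or without bridges, has a $2$-factor with $O(n/d)$ cycles.
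\end{abstract}

\section{Introduction}

This paper concerns the least number of disjoint cycles that cover a regular digraph. Digraphs may have loops and cycles of length two, but no parallel arcs, and a digraph is {\sl $d$-regular} if all in-degrees and out-degrees equal $d$. A {\sl cycle-factor} is a set of vertex-disjoint directed cycles covering all the vertices. By Hall's theorem, every $d$-regular digraph with $d\ge1$ has one. A disjoint union of complete digraphs with loops shows that $n/d$ cycles may be needed, where $n$ is the number of vertices. Magnant and Martin~\cite{MM} conjectured that cliques are the worst case for covering by paths: the vertices of a $d$-regular graph can always be partitioned into at most $n/(d+1)$ paths. When $d$ is linear in $n$ and $n$ is large, this was proved, even with cycles in place of paths, by Gruslys and Letzter~\cite{GL} for graphs and by Lo, Patel and Y{\i}ld{\i}z~\cite{LPY} for digraphs.

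\medskip

Less is known when $d$ is small compared with $n$. The general bounds for cycles come from estimates for permanents, an approach used by Alon~\cite{A} and by Vishnoi~\cite{V}. Vishnoi obtained a cycle-factor with $O(n/\sqrt{\log d})$ cycles in order to construct short travelling salesman tours in regular graphs. Feige, Ravi and Singh~\cite{FRS} then found partitions of regular graphs into $O(n/\sqrt d)$ paths. Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser~\cite{C1} showed that a uniformly random cycle-factor has $O((n\log d)/d)$ cycles on average. To our knowledge this is the best bound so far for cycle-factors, and it is the true order for a random cycle-factor of a union of complete digraphs. The same authors~\cite{C2} later removed the logarithm for partitions of undirected graphs into paths. As they point out in~\cite{C1}, that argument applies neither to cycle-factors nor to digraphs, and it gives no efficient algorithm.

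\medskip

We obtain the correct order of magnitude for cycle-factors of all regular digraphs.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every $d\ge1$, every $d$-regular digraph on $n$ vertices has a cycle-factor with at most $Cn/d$ cycles. A randomised polynomial-time algorithm finds one with probability at least $1/2$.
\end{theorem}

The proof is in Section~\ref{sec:main}. Deleting an arc from each cycle gives a partition of any $d$-regular digraph into $O(n/d)$ directed paths. Theorem~\ref{main} also finds, in randomised polynomial time, a spanning closed walk of length at most $(1+2C/d)n$ in any connected $d$-regular graph. To see this, replace each edge by two opposite arcs, take the cycle-factor, and connect its cycles by doubled edges along a tree. Such walks were known to exist~\cite{C2}, but the algorithm of~\cite{C1} gives length $(1+O((\log d)/d))n$. The error term $1/d$ has the right order~\cite{FRS}.

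A {\it $k$-factor} of a graph is a spanning $k$-regular subgraph. A graph is {\it $d$-tough} if every vertex set whose deletion leaves $t\ge2$ components has at least $dt$ vertices. The next theorem, proved in Section~\ref{sec:graphs}, covers undirected graphs by genuine cycles, of length at least three.

\begin{theorem}\label{graphs}
Let $2\le d<n$ be integers and let $G$ be a simple graph on $n$ vertices. Then $G$ has a $2$-factor with at most $5Cn/d$ cycles in each of the following cases: {\rm (a)} $G$ is $d$-regular and $d$ is even; {\rm (b)} $G$ is $d$-regular and has no bridge; {\rm (c)} $G$ is $d$-tough.
\end{theorem}

Our plan resembles that of Pra{\l}at, Verstra\"ete and Wormald~\cite{PVW}. They find a regular subgraph of a random graph by peeling down to a core, encoding a factor as a perfect matching, and excluding the obstructions in Tutte's theorem by first moment counts. Here the digraph is fixed and the matching is random. We join the cycles of a random cycle-factor two at a time, as in Karp's patching algorithm~\cite{K}, so an obstruction is now a short cycle that cannot be joined to another. We peel arcs to obtain cores in which every arc lies in many alternating $4$-cycles. First moment counts then show that a short cycle which meets a core can almost always be joined to another, and that few short cycles avoid the cores. Tutte's condition itself is needed only for Theorem~\ref{graphs}. For digraphs its place is taken by upper and lower bounds for the number of perfect matchings, which we compare as in~\cite{A,V,C1}. The upper bound is Huber's form~\cite{H} of Br\`egman's inequality~\cite{B}, which lets us expose the matching along its cycles.

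\medskip

Our constant is very large, and for paths in undirected graphs we do not improve on~\cite{C2}. Two questions are left open: (1) whether $C$ can be replaced by $1+o(1)$ as $d\to\infty$, and (2) the Magnant--Martin conjecture in its exact form.

\medskip

We write $uv$ for the arc with tail $u$ and head $v$, and identify cycles and cycle-factors with their arc sets. A $d$-regular digraph has $n\ge d$. Logarithms are natural. We fix $\eps=10^{-5}$, and call a cycle {\it short} if its length is at most $\eps d$.

\section{Factors of Digraphs}

Given a digraph $D$, let $\phi(D)$ be the bipartite graph with two copies of $V(D)$ as its parts, in which each arc joins the first copy of its tail to the second copy of its head. The cycle-factors of $D$ are the perfect matchings of $\phi(D)$. We first dispose of most cycles of length two.

\begin{lemma}\label{halve}
For $d\ge2$, every $d$-regular digraph $D$ on $n$ vertices has a spanning $\lfloor d/2\rfloor$-regular subdigraph with fewer than $n$ cycles of length two. It can be found in polynomial time.
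\end{lemma}

\begin{proof}
Removing a cycle-factor if necessary, we may assume that $d$ is even. Form the graph whose edges are the cycles of length two in $D$, and remove edge-disjoint cycles from it until a forest remains. Direct each removed cycle cyclically. Keep the arcs of $D$ that agree with these directions and discard their reverses. A vertex lying on $t$ removed cycles keeps $t$ arcs in each direction, and has $d-2t$ undecided arcs in each direction. The undecided arcs therefore split into even cycles of $\phi(D)$. Keep every second arc of each. The result is $(d/2)$-regular, and its cycles of length two correspond to edges of the forest.
\end{proof}

Define $g(0)=1$ and $g(x+1)=g(x)\,\e^{1/g(x)}$. Since $1+y\le\e^y\le1+y+y^2$ for $0\le y\le1$, we have $g(x)+1\le g(x+1)\le g(x)+1+1/g(x)$. Hence
\begin{equation}\label{g}
x+1\le g(x)\le x+2+\log x\qquad(x\ge1).
\end{equation}
A {\it matching} of $D$ is a set $M$ of arcs with distinct tails and distinct heads. If $w$ is not a head of $M$, let $x_M(w)$ be the number of in-neighbours of $w$ that are not tails of $M$. Put
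\[
\Phi(M)=\prod_{w\text{ not a head of }M}\frac{g(x_M(w))}{\e}.
\]
The next lemma is essentially due to Huber~\cite{H}. We include the proof.

\begin{lemma}\label{huber}
Let $M$ be a matching of any digraph.
\begin{itemize}
\item[\rm(i)] If $u$ is not a tail of $M$, and $w$ ranges over the out-neighbours of $u$ that are not heads of $M$, then
\[
\sum_w\frac{\Phi(M+uw)}{\Phi(M)}\le1\qquad\text{and}\qquad\frac{\Phi(M+uw)}{\Phi(M)}\le\frac{\e}{x_M(w)}.
\]
\item[\rm(ii)] At most $\Phi(M)$ cycle-factors contain $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y_w=1/g(x_M(w)-1)$ and $Y=\sum_wy_w$. Adding $uw$ removes the factor for $w$, and lowers $x_M(w')$ by one for every other $w'$ in the range. Since $g(x-1)/g(x)=\e^{-1/g(x-1)}$, we get $\Phi(M+uw)/\Phi(M)=y_w\e^{1-Y}$. Now (i) follows from $Y\e^{1-Y}\le1$ and $y_w\le1/x_M(w)$. Part (ii) follows from (i) by downward induction on $|M|$, because $\Phi(M)=1$ when $M$ is a cycle-factor.
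\end{proof}

The lower bound is the van der Waerden inequality of Egorychev~\cite{E} and Falikman~\cite{F}, in the following form (see Gurvits~\cite{Gu}).

\begin{theorem}\label{vdw}
Every non-negative $n\times n$ matrix $(a_{ij})$ has permanent at least
\[
\frac{n!}{n^n}\ \inf_{y_1,\dots,y_n>0}\ \frac{\prod_i\sum_ja_{ij}y_j}{\prod_jy_j}.
\]
\end{theorem}

From here until the end of Section~\ref{sec:cores}, $D$ is a $d$-regular digraph on $n$ vertices and $d$ exceeds a sufficiently large absolute constant. Write $\Phi_0=\Phi(\emptyset)=(g(d)/\e)^n$. Let $\pi$ be a random cycle-factor of $D$, where a cycle-factor with $j$ loops has probability proportional to $d^{-2j}$.

\begin{lemma}\label{transfer}
For every set $\mathcal A$ of cycle-factors,
\[
\pr(\pi\in\mathcal A)\le d^{4n/d}\,|\mathcal A|/\Phi_0.
\]
Moreover, $\pi$ has at least $3n/d$ loops with probability at most $d^{-2}$.
\end{lemma}

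\begin{proof}
The total weight $Z$ is the permanent of the adjacency matrix of $D$, with each loop given the entry $d^{-2}$. Apply the inequality of arithmetic and geometric means to the $d$ non-zero terms in each row. As each column also has $d$ non-zero entries, the infimum in Theorem~\ref{vdw} is at least $d^nd^{-2n/d}$. So $Z\ge(d/\e)^nd^{-2n/d}$, and~\eqref{g} gives
\[
\Phi_0/Z\le\e^{n(2+\log d)/d}\,d^{2n/d}\le d^{4n/d}.
\]
All weights are at most $1$, which proves the first claim. By Lemma~\ref{huber}(ii), the cycle-factors with at least $3n/d$ loops have total weight at most $d^{-6n/d}\Phi_0$. Their probability is thus at most $d^{-2n/d}\le d^{-2}$.
\end{proof}

A {\it cycle system} is a union of vertex-disjoint cycles, possibly none. Given a cycle system $M$ and a vertex $v$ outside it, we define the {\it $M$-walk from $v$} as follows. Suppose the walk is at $u$, and let $N$ consist of $M$ and the arcs traversed so far. For each out-neighbour $w$ of $u$ that is not a head of $N$, the walk moves to $w$ with probability $\Phi(N+uw)/\Phi(N)$. With the remaining probability it dies. It stops if it returns to $v$. Lemma~\ref{huber}(i) shows that this is well defined. If $\gamma$ is a cycle through $v$ disjoint from $M$, the walk traces $\gamma$ with probability
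\[
p_M(\gamma)=\Phi(M\cup\gamma)/\Phi(M).
\]
Call a step to $w$ {\it tame} if $x_N(w)\ge d/2$ when it is taken. For every history and every vertex $w$,
\begin{equation}\label{tame}
\pr(\text{the next step is tame and goes to }w)\le2\e/d.
\end{equation}

Let $\mathcal C$ be a family of short cycles, and suppose that a non-empty set $R(\gamma)$ of arcs of $\gamma$ is specified for each $\gamma\in\mathcal C$. Let $ab$ and $bc$ be consecutive arcs of $\gamma$. We say that $ab$ is {\it clear of $M$} if each of $a,b,c$ has at most $d/2$ in-neighbours in $V(M\cup\gamma)$. In that case, if an $M$-walk traces $\gamma$, its steps to $a$, $b$ and $c$ are tame. We say that $\gamma$ is {\it clear of $M$} if it is vertex-disjoint from $M$ and at least half of the arcs in $R(\gamma)$ are clear of $M$. This property is preserved when cycles are removed from $M$.

\begin{lemma}\label{count}
Suppose that, for every cycle system $M$, the sum of $p_M(\gamma)$ over all $\gamma\in\mathcal C$ clear of $M$ is at most $\Lambda$. Then for every integer $m\ge1$, at most $(\e\Lambda/m)^m\Phi_0$ cycle-factors contain $100m$ or more cycles of $\mathcal C$.
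\end{lemma}

\begin{proof}
Consider such a cycle-factor, and pick each of its cycles in $\mathcal C$ independently with probability $1/50$. Condition on picking $\gamma$. A vertex of $\gamma$ has at most $\eps d\le d/4$ in-neighbours on $\gamma$, and on average at most $d/50$ on the other picked cycles. So it has more than $d/2$ in all with probability at most $4/50$. Each arc of $R(\gamma)$ thus fails to be clear of the other picked cycles with probability at most $12/50$. By Markov's inequality, $\gamma$ fails to be clear of them with probability at most $24/50<1/2$. The expected number of picked cycles that do not fail is therefore at least $m$. Hence the cycle-factor contains $m$ cycles of $\mathcal C$, each clear of the union of the other $m-1$.

In each of the $m!$ orderings $\gamma_1,\dots,\gamma_m$ of these cycles, every $\gamma_i$ is clear of $\gamma_1\cup\dots\cup\gamma_{i-1}$. Sum $\Phi(\gamma_1\cup\dots\cup\gamma_m)$ over all sequences in $\mathcal C$ with this property, first over $\gamma_m$, then over $\gamma_{m-1}$, and so on. The total is at most $\Lambda^m\Phi_0$. By Lemma~\ref{huber}(ii), the number of cycle-factors in question is at most $\Lambda^m\Phi_0/m!\le(\e\Lambda/m)^m\Phi_0$.
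\end{proof}

\section{Structure of the cores}\label{sec:cores}

Put
\[
q=\lceil d^{1.7}/4\rceil,\qquad\mu=q/d\ge d^{0.7}/4,\qquad s=nd^{-3/2}.
\]
Let $K$ be a set of arcs and let $uv\in K$. A {\it partner} of $uv$ in $K$ is an arc $u'v'\in K$ such that $uv'$ and $u'v$ also lie in $K$. We allow $u'=u$ and $v'=v$. A {\it core} is a non-empty set $K$ of at most $d^2$ arcs, each of which has at least $q$ partners in $K$.

\begin{lemma}\label{cores}
The arcs of $D$ can be partitioned into at most $n$ cores and a set $E_0$ with the following property. For all vertex sets $X,Y$ of size at most $d$, fewer than $d^{1.9}$ arcs of $E_0$ go from $X$ to $Y$.
\end{lemma}

\begin{proof}
Let $K$ be a set of $t\ge d^{1.9}$ arcs from $X$ to $Y$, where $|X|,|Y|\le d$. We show that $K$ contains a core. By two applications of the Cauchy--Schwarz inequality, the number of quadruples $(u,u',v,v')$ with $uv,uv',u'v,u'v'\in K$ is at least
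\[
\frac{t^4}{|X|^2|Y|^2}\ge td^{1.7}.
\]
Repeatedly delete an arc that has fewer than $q$ partners among the remaining arcs. An arc can play four roles in a quadruple, so each deletion destroys at most $4(q-1)<d^{1.7}$ quadruples. The process therefore stops before all $t$ arcs are gone, and it leaves a core.

Now remove cores from $D$ for as long as possible, and let $E_0$ be what remains. Each core has at least $q\ge d$ arcs, so there are at most $n$ of them.
\end{proof}

We fix such a partition, and from now on a core means one of its members. For every arc $f$ in a core, fix a set $Q(f)$ of exactly $q$ partners of $f$ in that core. One expects a cycle-factor to contain about $\mu$ arcs of $Q(f)$. The next two lemmas show that it is very rare for it to contain far fewer, or for many of them to lie on one short cycle.

Say that a cycle-factor $\sigma$ {\it starves} a core if $|\sigma\cap Q(f)|\le\mu/10$ for some arc $f$ of the core.

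\begin{lemma}\label{starved}
At most $\exp(-nd^{-0.8}/16)\,\Phi_0$ cycle-factors starve $s$ or more cores.
\end{lemma}

\begin{proof}
Let $m=\lceil s\rceil$ and $J=m\mu/10$. Fix arcs $f_1,\dots,f_m$ in distinct cores. There are at most $\binom{nd}{m}\le(\e d^{5/2})^m$ ways to choose this set. Let $Q=Q(f_1)\cup\dots\cup Q(f_m)$, so that $|Q|=mq$. It suffices to count the cycle-factors $\sigma$ for which $M=\sigma\cap Q$ has size $j\le J$.

Fix $M$, and let $q_w$ be the number of arcs of $Q$ with head $w$. The sum of $q_w$ over the vertices that are not heads of $M$ is at least $mq-jd\ge0.9mq$. Also $g(d-y)\le g(d)\e^{-y/g(d)}$ for integers $0\le y\le d$, and $d\le g(d)\le9d/8$. By Lemma~\ref{huber}(ii), applied to the digraph $(D-Q)\cup M$, the number of choices for $\sigma$ is at most
\[
\prod_{w\text{ not a head of }M}\frac{g(d-q_w)}{\e}\le\Phi_0\Bigl(\frac\e d\Bigr)^j\e^{-0.8m\mu}.
\]
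To sum over $M$, we use
\[
\sum_{j\le J}\binom{mq}{j}\Bigl(\frac\e d\Bigr)^j\le\sum_{j\le J}10^j\,\frac{(\e J)^j}{j!}\le10^J\e^{\e J}\le\e^{0.51m\mu}.
\]
The total is at most $(\e d^{5/2})^m\e^{-0.29m\mu}\Phi_0\le\e^{-m\mu/4}\Phi_0$. Finally, $m\mu/4\ge nd^{-0.8}/16$.
\end{proof}

Call a short cycle $\gamma$ {\it crowded} if it has an arc $f$, lying in a core, with $|\gamma\cap Q(f)|>\mu/10$.

\begin{lemma}\label{crowded}
At most $\exp(-nd^{-0.8}/16)\,\Phi_0$ cycle-factors contain $100\lceil n/d\rceil$ or more crowded cycles.
\end{lemma}

\begin{proof}
For each crowded cycle $\gamma$, choose a witness $f$ and put $R(\gamma)=\gamma\cap Q(f)$. Fix a cycle system $M$ and an arc $f$ whose tail is outside $M$, and run the $M$-walk from that tail. Suppose that it traces a crowded cycle $\gamma$ which has witness $f$ and is clear of $M$. Then more than $\mu/20$ arcs of $\gamma\cap Q(f)$ are clear of $M$. Ignore the first step, and keep those of these arcs whose positions have the more common parity. We obtain $j=\lceil\mu/50\rceil$ pairwise non-consecutive indices $i$ with $2\le i\le\eps d$, such that steps $i-1$ and $i$ are tame and step $i$ is an arc of $Q(f)$.

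For a given index $i$, condition on the first $i-2$ steps. There are $q$ choices for the arc $ab\in Q(f)$, and the next two steps must be tame and go to $a$ and $b$. By~\eqref{tame}, this has probability at most $q(2\e/d)^2=4\e^2\mu/d$. So the walk has $j$ such indices with probability at most
\[
\binom{\lfloor\eps d\rfloor}{j}\Bigl(\frac{4\e^2\mu}{d}\Bigr)^j\le(200\e^3\eps)^j\le\e^{-\mu/50}.
\]
Summing over $f$, we may take $\Lambda=nd\,\e^{-\mu/50}$ in Lemma~\ref{count}. With $m=\lceil n/d\rceil$ we have
\[
(\e\Lambda/m)^m\le(\e d^2\e^{-\mu/50})^m\le\e^{-m\mu/100}\le\exp(-nd^{-0.8}/16).\qedhere
\]
\end{proof}

It remains to count short cycles that stay mostly outside the cores. Let $B$ be a set of arcs containing both arcs of every cycle of length two. A short cycle is {\it $B$-heavy} if it is not a loop and at least half of its arcs lie in $E_0\cup B$.

\begin{lemma}\label{heavy}
For every integer $m\ge1$, at most $(\e\Lambda_B/m)^m\Phi_0$ cycle-factors contain $100m$ or more $B$-heavy cycles, where
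\[
\Lambda_B=\Bigl(\frac{120|B|}{d^2}+\frac{650n}{d^{1.1}}\Bigr)\log d.
\]
\end{lemma}

\begin{proof}
Put $R(\gamma)=\gamma\cap(E_0\cup B)$, and fix a cycle system $M$ and a length $\ell\ge2$. We bound the sum of $p_M(\gamma)$ over the pairs $(\gamma,ab)$, where $\gamma$ is a $B$-heavy cycle of length $\ell$ disjoint from $M$, and $ab\in R(\gamma)$ is clear of $M$.

If $ab\in B$, start the $M$-walk at $a$. To trace $\gamma$, its first step must go to $b$ and its $\ell$th step to $a$, and both steps are tame. By~\eqref{tame}, these pairs contribute at most $|B|(2\e/d)^2$.

If $ab\in E_0\setminus B$, then $\ell\ge3$. Start the walk at the successor $c$ of $b$ on $\gamma$, and note that $\gamma$ and $c$ determine $ab$. Condition on the first $\ell-3$ steps, and let $x$ be the vertex reached. The last three steps are tame and go to $a$, $b$ and $c$. Here $ab$ is an arc of $E_0$ from the out-neighbourhood of $x$ to the in-neighbourhood of $c$. By Lemma~\ref{cores} there are fewer than $d^{1.9}$ such arcs. Summing over $c$, these pairs contribute at most $nd^{1.9}(2\e/d)^3$.

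A $B$-heavy cycle of length $\ell$ that is clear of $M$ belongs to at least $\ell/4$ pairs. So the sum in Lemma~\ref{count} is at most
\[
\sum_{\ell=2}^{d}\frac4\ell\Bigl(\frac{4\e^2|B|}{d^2}+\frac{8\e^3n}{d^{1.1}}\Bigr)\le\Lambda_B.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

If $d$ is bounded by an absolute constant, any cycle-factor will do, provided $C$ is large. By Lemma~\ref{halve}, at the cost of a factor $3$ in $C$, we may therefore assume that $d$ is large and that $D$ has fewer than $n$ cycles of length two.

Suppose that arcs $uv$ and $u'v'$ lie on different cycles of a cycle-factor, and that $uv'$ and $u'v$ are arcs of $D$. Replacing the first two arcs by the last two joins the two cycles into one. We call this a {\it patch}. Starting from the random cycle-factor $\pi$, apply patches, chosen by any fixed deterministic rule, until none is available. Call the result $\pi^*$. We show that $\pi^*$ has at most $2\cdot10^5\,n/d$ cycles with probability at least $1-5d^{-2}$.

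This also proves the algorithmic statement. The method of Jerrum, Sinclair and Vigoda~\cite{JSV} samples a perfect matching of an edge-weighted bipartite graph, with probability proportional to the product of its weights, to within any fixed total variation distance in polynomial time. There are fewer than $n$ patches, and the cores are used only in the analysis.

\medskip

Write $L=\log d$ and $T=nL^2/d$. We first show that, with probability at least $1-5d^{-2}$, all of the following hold.
\begin{itemize}
\item[(A)] $\pi$ has fewer than $3n/d$ loops.
\item[(B)] $\pi$ has at most $T$ cycles.
\item[(C)] $\pi^*$ starves fewer than $s$ cores and has fewer than $100\lceil n/d\rceil$ crowded cycles.
\item[(D)] Whenever $B$ consists of the arcs of fewer than $s$ cores together with the arcs of all cycles of length two, $\pi$ has fewer than $100\lceil100n/d\rceil$ $B$-heavy cycles.
\end{itemize}

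By Lemma~\ref{transfer}, (A) fails with probability at most $d^{-2}$.

For (B), which is a weak form of the main result of~\cite{C1}, apply Lemma~\ref{heavy} with $B$ the set of all arcs and $m=\lceil1000nL/d\rceil$. Then $\Lambda_B\le130nL/d$, so $\e\Lambda_B/m\le1/\e$. By Lemma~\ref{transfer}, the probability that $\pi$ has $100m$ or more short cycles other than loops is at most $d^{4n/d}\e^{-m}\le d^{-2}$. If this does not happen and (A) holds, then $\pi$ has at most $100m+3n/d+n/(\eps d)\le T$ cycles.

If (B) holds, then at most $T$ patches are made, so $\pi$ and $\pi^*$ differ at no more than $2T$ tails. The number of cycle-factors that satisfy (B) and lead to a given $\pi^*$ is thus at most
\[
\sum_{j\le2T}\binom njd^j\le\Bigl(\frac{\e nd}{2T}\Bigr)^{2T}\le d^{4T}=\exp(4nL^3/d).
\]
By Lemmas~\ref{transfer}, \ref{starved} and~\ref{crowded}, the probability that (B) holds and (C) fails is at most
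\[
2\exp\Bigl(\frac nd\Bigl(4L+4L^3-\frac{d^{0.2}}{16}\Bigr)\Bigr)\le2d^{-2}.
\]

In (D), the number of choices for $B$ is at most $\sum_{j\le s}\binom nj\le(\e n/s)^s\le d^{n/d}$. Each has $|B|\le sd^2+2n\le3n\sqrt d$, and so $\Lambda_B\le nd^{-1.09}$. With $m=\lceil100n/d\rceil$ we get $(\e\Lambda_B/m)^m\le d^{-9n/d}$. By Lemmas~\ref{transfer} and~\ref{heavy}, (D) fails with probability at most $d^{(1+4-9)n/d}\le d^{-2}$.

\medskip

Now assume (A)--(D). Let $B$ consist of the arcs of the cores starved by $\pi^*$, together with the arcs of all cycles of length two. By (C), this set is one of those covered by (D). We count the cycles $\gamma^*$ of $\pi^*$ in three cases.

\case{1}{$\gamma^*$ is not short.}

There are at most $n/(\eps d)=10^5n/d$ such cycles.

\case{2}{$\gamma^*$ is crowded.}

By (C), there are fewer than $100\lceil n/d\rceil\le200n/d$ such cycles.

\case{3}{$\gamma^*$ is short and not crowded.}

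We claim that every arc $f$ of $\gamma^*$ lies in $E_0\cup B$. Otherwise $f$ lies in a core that is not starved, so $\pi^*$ contains more than $\mu/10$ arcs of $Q(f)$. At most $\mu/10$ of them lie on $\gamma^*$. Hence some partner of $f$ lies on another cycle of $\pi^*$, and a patch is available. This contradicts the definition of $\pi^*$.

The cycle $\gamma^*$ was formed from $j\ge1$ cycles of $\pi$ by $j-1$ patches, each of which removed two arcs. So one of these $j$ cycles, say $\gamma$, has all but at most one of its arcs on $\gamma^*$. The cycle $\gamma$ is short, because $V(\gamma)\subseteq V(\gamma^*)$. If it has length two, both its arcs are in $B$. If it has length $\ell\ge3$, at least $\ell-1$ of its arcs are in $E_0\cup B$. Thus $\gamma$ is either a loop or a $B$-heavy cycle. Different cycles $\gamma^*$ give different cycles $\gamma$, so (A) and (D) bound the number of cycles in this case by
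\[
3n/d+100\lceil100n/d\rceil\le10103\,n/d.
\]

\medskip

The three cases together give fewer than $2\cdot10^5\,n/d$ cycles. \qed

\section{Proof of Theorem \ref{graphs}}\label{sec:graphs}

It is enough to find a $k$-factor of $G$ for some even $k\ge2d/5$. Indeed, orienting each of its components along an Euler tour gives a $(k/2)$-regular digraph with no loops and no cycles of length two. By Theorem~\ref{main}, this digraph has a cycle-factor with at most $2Cn/k\le5Cn/d$ cycles, and these cycles form a $2$-factor of $G$.

In case (a) we take $k=d$. In case (c) we take $k=2\lfloor d/2\rfloor$, and use the theorem of Enomoto, Jackson, Katerinis and Saito~\cite{EJKS} that a $k$-tough graph on $n\ge k+1$ vertices has a $k$-factor if $kn$ is even.

In case (b) we may assume that $d$ is odd. We take $k=2\lfloor d/3\rfloor\ge2d/5$. The existence of this factor goes back to B\"abler~\cite{Ba}, and we verify it directly. Let $\lambda(X,Y)$ denote the number of edges between disjoint vertex sets $X$ and $Y$. For even $k$, Tutte's theorem~\cite{T} states that $G$ has a $k$-factor if and only if, for all disjoint $S,U\subseteq V(G)$,
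\begin{equation}\label{tutte}
k|S|+\sum_{v\in U}d(v)-k|U|-\lambda(S,U)\ge\omega(S,U).
\end{equation}
Here $\omega(S,U)$ is the number of components $H$ of $G-(S\cup U)$ for which $\lambda(H,U)$ is odd.

Put $\theta=k/d\le2/3$. The left side of~\eqref{tutte} equals
\[
\theta d|S|+(1-\theta)d|U|-\lambda(S,U)\ \ge\ \sum_H\bigl(\theta\lambda(H,S)+(1-\theta)\lambda(H,U)\bigr),
\]
where the sum is over all components $H$ of $G-(S\cup U)$. If $\lambda(H,U)\ge3$, the term for $H$ is at least $3(1-\theta)\ge1$. If $\lambda(H,U)=1$, then $\lambda(H,S)\ge1$ because $G$ has no bridge, and the term is again at least $1$. All other terms are non-negative, so~\eqref{tutte} holds. \qed

\end{document}
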